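\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\tu}{\tilde u}
\newcommand{\txi}{\tilde\xi}
\newcommand{\teta}{\tilde\eta}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
{\theoremstyle{definition}\newtheorem{exa}[thm]{Example}}

\begin{document}
\title[Tropical covers and KPZ exponents]{Tropical covers and the KPZ
exponents of a random triangulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We glue $2d$ equilateral triangles along a uniform Eulerian triangulation
of the sphere. We prove that the mean of $\log(\det'\Delta/\Area)$ is
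$Cd-\frac35\log d+O(1)$, and that after uniformization the mean logarithm
of the size of a typical cell is $-\frac32\log d+O(1)$. Both coefficients
are those predicted by Liouville quantum gravity. They come from exact
formulas, obtained by applying Weil reciprocity to tropical covers.
\end{abstract}

\maketitle

The Hurwitz numbers of the sphere with three critical values count Belyi
functions, or equivalently surfaces glued from equilateral triangles
\cite{VS}. Such a surface has a conformal structure, which is very hard to
read from the gluing. For a large random triangulation of the sphere this
structure should be governed by Polyakov's theory of random surfaces
\cite{Po}, whose exponents were predicted by Knizhnik, Polyakov and
Zamolodchikov \cite{KPZ}, David \cite{Da}, and Distler and Kawai
\cite{DK}. The best known prediction describes the sum over all
triangulations of the weight $(\det'\Delta/\Area)^{-\mathbf c/2}$, where
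$\Delta$ is the Laplacian and $\mathbf c$ is called the central charge.

We prove this prediction \emph{to first order at $\mathbf c=0$}, for
Eulerian triangulations. We also prove the predicted value of the mean
logarithmic size of a cell in the uniformized surface. Both statements are
in Theorem \ref{main}.

The conformal structure of random triangulations was studied by Gill and
Rohde \cite{GR}, and by Curien \cite{Cu}, who obtained the exponent of the
boundary under an unproved assumption. Convergence of conformally embedded
maps to Liouville quantum gravity, conjectured in \cite{DS}, is the subject
of the recent preprints \cite{HY,HWWM,Op}. These limit theorems concern the
macroscopic scale. As far as we know they give neither the size of one cell
nor the determinant, whose universal part is a correction of order $\log d$
to a term of order $d$. Weighting by determinants has been studied for
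surfaces built in the continuum \cite{APPS,Det}, and the corresponding
question for triangulations is recorded there as open.

Our method is algebraic. The correspondence theorem of Bertrand, Brugall\'e
and Mikhalkin \cite{BBM}, which extends \cite{CJM}, reduces every Hurwitz
number to counts of Belyi functions placed at the vertices of tropical
covers. We use it in the opposite direction. Covers with a fourth, simple,
critical value form a curve, and Weil reciprocity on this curve ties
together the conformal structures at the vertices of its tropical covers.
The resulting equation can be solved for all ramification profiles at once
(Theorem \ref{formula}). The boundary of Hurwitz spaces was used earlier by
Couveignes \cite{Co} to compute covers, and by Kokotov, Korotkin and Zograf
\cite{KKZ} to find the divisor of the tau function, the holomorphic
counterpart of $\det'\Delta$.

\section{Belyi functions}\label{classical}

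We work with the following objects:
\begin{itemize}
\item a \emph{Belyi function} is a rational function
 $f:\CC P^1\to\CC P^1$ of degree $d\ge1$, unramified outside
 $\{0,1,\infty\}$, and taken up to automorphisms of the source;
\item the three values $c\in\{0,1,\infty\}$ are the \emph{colors}, and the
 points of $I_c=f^{-1}(c)$ are the \emph{vertices} of color $c$; there are
 $d+2$ vertices in all;
\item $a_i$ is the ramification index at the vertex $i$, and
 $D_c=\sum_{i\in I_c}a_i\log a_i$;
\item $s_i$ is a local parameter at $i\in I_c$ with
 $s_i^{a_i}=\tau_c\circ f$, where $\tau_0(t)=t$, $\tau_1(t)=t-1$ and
 $\tau_\infty(t)=1/t$;
\item the \emph{cell} of $i$ is the component of $\{|\tau_c\circ f|<1\}$
 containing $i$; the function $s_i$ maps it conformally onto the unit disk.
\end{itemize}

The graph $f^{-1}(\RR P^1)$ is a triangulation with $2d$ faces and properly
3-colored vertices, and every such triangulation of the oriented sphere
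comes from exactly one $f$. Multiple edges are allowed. For a suitable
constant $\lambda$, the metric $\lambda|df|/|f(f-1)|^{2/3}$ makes each face
equilateral of side 1. We write $\det'\Delta$ for the zeta-regularized
determinant of its Friedrichs Laplacian, with the zero eigenvalue omitted.

\begin{defi}
Let $z$ be a coordinate in which all vertices $z_i$ are finite, and put
$\sigma_i=\log|s_i'(z_i)|$. The length between two distinct vertices is
$$\ell_{ij}=2\log|z_i-z_j|+\sigma_i+\sigma_j .$$
We set $\ell_{ii}=0$.
\end{defi}

This number does not depend on $z$. It is the complex analogue of twice the
logarithm of a $\lambda$-length of Penner \cite{Pe}. If three vertices
$i,j,l$ are placed at $0,1,\infty$, then
\begin{equation}\label{radius}
\log|s_i'(0)|=\tfrac12(\ell_{ij}+\ell_{il}-\ell_{jl}).
\end{equation}

\begin{lemma}\label{linear}
There is a number $k(f)$ such that for each vertex $i$ and each color $c$,
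$$\sum_j\ell_{ij}-\sum_{j\in I_c}a_j\ell_{ij}
 =k(f)+D_c+\sum_j\log a_j-2\log a_i .$$
\end{lemma}
\begin{proof}
Write $f=P_0/P_\infty$ and $P_1=P_0-P_\infty$, so that
$P_c=\pi_c\prod_{j\in I_c}(z-z_j)^{a_j}$. At a vertex $i\in I_c$ the two
other polynomials have the same modulus $M_i$, and
$|\tau_c\circ f|\sim|P_c|/M_i$. Hence
$$a_i\sigma_i=\log|\pi_c|-\log M_i
 +\sum_{j\in I_c\setminus\{i\}}a_j\log|z_i-z_j| .$$
Put $\mu_i=2\log M_i+d\sigma_i$ and
$b_c=\sum_{j\in I_c}a_j\sigma_j-2\log|\pi_c|$. Whether or not $i$ has color
$c$, we get
\begin{equation}\label{mass}
\sum_{j\in I_c}a_j\ell_{ij}=\mu_i+b_c .
\end{equation}
Comparing zeros and degrees gives
$P_0'P_\infty-P_0P_\infty'=\varpi P_0P_1P_\infty/\prod_j(z-z_j)$ for a
constant $\varpi$. Letting $z\to z_i$, we find
$a_i\prod_{j\ne i}|z_i-z_j|=|\varpi|M_i$. With
$b=2\log|\varpi|+\sum_j\sigma_j$ this reads
\begin{equation}\label{count}
\sum_j\ell_{ij}=\mu_i+b-2\log a_i .
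\end{equation}
Now we use the symmetry of $\ell$. Computing
$\sum_{i\in I_c,\,j\in I_{c'}}a_ia_j\ell_{ij}$ in two ways shows that
$\sum_{i\in I_c}a_i\mu_i-db_c$ is independent of $c$. Computing
$\sum_{i\in I_c}\sum_ja_i\ell_{ij}$ in two ways gives
$$\sum_{i\in I_c}a_i\mu_i+db-2D_c=\sum_j\mu_j+(d+2)b_c .$$
So $b_c+D_c$ is independent of $c$, and we can take
\begin{equation}\label{defk}
k(f)=b-b_c-D_c-\sum_j\log a_j .\qedhere
\end{equation}
\end{proof}

\begin{exa}\label{cyclic}
For $f=z^d$ the length between $0$ and $\infty$ is zero, and the length
between $0$ and a $d$th root of unity is $\log d$. Taking for $i$ the
origin and $c=1$, we find $k(f)=0$.
\end{exa}

The number $k(f)$ is the nonlocal part of the determinant. This is a
reformulation of results of Kalvin \cite{Ka1,Ka2}.

\begin{prop}\label{det}
There are a constant $C$ and a function $\chi$ of polynomial growth, both
independent of $f$, such that
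$$\log\frac{\det'\Delta}{\Area}=-\frac{k(f)}6+\sum_j\chi(a_j)+C .$$
\end{prop}
\begin{proof}
Consider a flat metric $e^{\phi}\prod_j|z-z_j|^{\beta_j}|dz|$, where $\phi$
is a constant, $\beta_j>-1$ and $\sum\beta_j=-2$. Let
$e^{\phi_j}|z-z_j|^{\beta_j}|dz|$ be its leading term at $z_j$. The
Aurell--Salomonson formula, proved in \cite[Theorem 1.1 and \S3.2]{Ka1},
states that
$$\log\frac{\det'\Delta}{\Area}
=\frac16\sum_j\frac{\beta_j\phi_j}{\beta_j+1}-\frac\phi3
 -\sum_j\mathcal C(\beta_j)+\text{const}.$$
Here $\mathcal C$ is a universal function, and its expression at rational
points \cite[\S1.1]{Ka1} shows that $\mathcal C(a/3-1)$ grows polynomially
with the integer $a$. For our metric,
$$\beta_j=\frac{a_j}3-1,\qquad
e^\phi=\lambda|\varpi|\,|\pi_0\pi_1\pi_\infty|^{1/3},\qquad
\phi_j=(\beta_j+1)\sigma_j+\log(\lambda a_j).$$
Thus $\sum_j\beta_j\sigma_j-2\phi=\frac13(b_0+b_1+b_\infty)-b-2\log\lambda$,
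and we conclude by (\ref{defk}).
\end{proof}

\section{Tropical covers and mean lengths}

\subsection{Generating series}

Take variables $q$ and $p_{c,a}$, where $c$ is a color and $a\ge1$, and let
$R=\RR[p_{c,a},p_{c,1}^{-1}][[q]]$. A \emph{vector field} is a derivation
$X=\sum X_{c,a}\,\partial/\partial p_{c,a}$ with arbitrary coefficients in
$R$. For $i\in I_c$ we abbreviate $p_{c,a_i}$ to $p_i$ and $X_{c,a_i}$ to
$X_i$. With $\wt(f)=q^d\prod_ip_i/|\Aut f|$, we set
$$F=\sum_f\wt(f),\qquad G=\sum_f\wt(f)k(f),$$
$$S(X,Y)=\sum_f\wt(f)\sum_{i\ne j}\frac{X_iY_j}{p_ip_j}\,\ell_{ij}.$$
The coefficients of $F$ are the genus 0 Hurwitz numbers with three critical
values. We want to express $S$ and $G$ through $F$.

Let $\B$ be the ring of Laurent series over $R$, in $z$ or in $(z,w)$, whose
exponents are bounded below modulo each power of $q$. We denote by
$\varphi_A$ the coefficient of $z^A$ in $\varphi$, and we put
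$$\oint\varphi\,\frac{dz}z=\varphi_0,\qquad
L\varphi=\sum_{A\ne0}\log|A|\;\varphi_Az^A .$$
With $F_{c,a}=\partial F/\partial p_{c,a}$, define for each color
$$u_c=\sum_{a\ge1}\left(p_{c,a}z^a+aF_{c,a}z^{-a}\right).$$
Let $\eta_c$ and $\xi^X_c$ be the series without constant term such that
$d\eta_c=u_c\,dz/z$ and $d\xi^X_c=(Xu_c)\,dz/z$. A vector field $X$ amounts
to a free choice of the positive parts of the three series $\xi^X_c$. The
symmetry of the second derivatives of $F$ says that
\begin{equation}\label{isotropy}
\sum_c\oint\xi^X_c\,d\xi^Y_c=0 .
\end{equation}

We need the vector fields
$$\Lambda_c=\sum_aa\,p_{c,a}\frac{\partial}{\partial p_{c,a}},\qquad
E_c=\sum_{c',a}p_{c',a}\frac{\partial}{\partial p_{c',a}}-\Lambda_c .$$
They multiply $\wt(f)$ by $d$ and by $2$ respectively. It follows that
\begin{equation}\label{euler}
\xi^{E_c}_{c'}=\eta_{c'}-\delta_{cc'}u_c .
\end{equation}
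Multiply the identity of Lemma \ref{linear} by $\wt(f)X_i/p_i$ and sum over
$i$ and $f$. The term $D_c$ gives $\sum_aa\log a\,X(p_{c,a}F_{c,a})$, and
the last two terms give
$\sum_{c',a}\log a\,(p_{c',a}XF_{c',a}-X_{c',a}F_{c',a})$. In the above
notation,
\begin{equation}\label{SE}
S(E_c,X)=XG-\oint L\xi^X_c\,du_c+\sum_{c'}\oint L\eta_{c'}\,d\xi^X_{c'} .
\end{equation}

\subsection{A moving critical value}

\begin{defi}
Given a vector field $X$, let $UX$ be the vector field such that
$\xi^{UX}_c$ and $u_c\xi_c^X$ have the same positive part for each $c$.
\end{defi}

\begin{prop}\label{weil}
The series $\xi^{UX}_c$ and $u_c\xi^X_c$ differ by a constant, and
$$S(UX,Y)-S(X,UY)=\sum_c\oint
 \left(\xi^X_c\,L\xi^Y_c-\xi^Y_c\,L\xi^X_c\right)du_c .$$
\end{prop}
\begin{proof}
Consider rational functions $f$ of degree $d$ with exactly one critical
point $x$ outside $f^{-1}\{0,1,\infty\}$, this point being simple. Vertices
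and the parameters $s_i$ are defined as before. Triples $(f,i,j)$, where
$i\ne j$ are vertices, have no automorphisms. They form an algebraic curve
$\mathcal H$, on which $t=f(x)$ is a finite unramified covering of
$\CC\setminus\{0,1\}$. We give each component of $\mathcal H$ the weight
$q^dX_iY_j\prod_{l\ne i,j}p_l$.

Let $g_1$ be the value at $x$ of the coordinate which has its zero at $i$,
its pole at $j$, and the same differential as $s_i$ at $i$. Define $g_2$ by
exchanging $i$ and $j$. Suitable powers of $g_1$ and $g_2$ are invertible
regular functions on $\mathcal H$. On each sheet of $\mathcal H$ near $t=c$
we can therefore write
$$\log|g_n|=o_n\log|\tau_c(t)|+l_n+o(1),\qquad n=1,2 .$$
A principal divisor has degree zero, and the product of the tame symbols of
two functions is 1 by Weil reciprocity \cite[III.4]{Se}. Hence
\begin{equation}\label{reciprocity}
\sum o_1=0,\qquad \sum(o_1l_2-o_2l_1)=0,
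\end{equation}
where the sums run over the three colors and over the sheets of any one
component. Note that $o_1l_2-o_2l_1$ does not change if $\tau_c(t)$ is
multiplied by a constant.

We describe the sheets near $t=c$ by tropical covers, as in the proof of the
correspondence theorem of \cite{BBM}. Cut the target along a circle which
separates $\{c,t\}$ from the two other colors. Over the disk containing $c$
and $t$, all components are cyclic covers except the one containing $x$,
which we call central. A transposition either joins two cycles or cuts one.
So the central component has either two vertices and one boundary circle, or
one vertex and two boundary circles. As the tropical cover is a tree, it has
three branches at its central vertex, each of one of the following kinds:
\begin{itemize}
\item an end, that is, a vertex of $f$ of index $a$; we give it the signed
 weight $a$;
\item an edge of weight $a$, leading to a Belyi function with a
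 distinguished vertex $*$ of color $c$ and index $a$; we give it the signed
 weight $-a$.
\end{itemize}
The signed weights add up to zero. When $t\to c$, the function $f$ converges
to the admissible cover \cite{HM} made of these pieces.

If $i$ and $j$ lie on the same branch, then $i,j,x$ tend to three distinct
points of one Belyi function, so $o_1=o_2=0$. Otherwise let $A$, $B$, $C$ be
the signed weights of the branch of $i$, the branch of $j$, and the third
branch. The central component, with these branches placed at
$y=0,\infty,1$, is $\tau y^A(1-y)^C$. Its critical point is $y=-A/B$, and
the critical value $\tau_c(t)$ determines $\tau$ as a constant multiple of
$\tau_c(t)$. So this component is unique and has no automorphisms. An edge
of weight $a$ can be glued in $a$ ways. The total weight of the sheets of
type $(c,A,B,C)$, over all degrees, is therefore
$$(Xu_c)_A\,(Yu_c)_B\,(u_c)_C .$$

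On such a sheet, let $y$ be the coordinate with $y(i)=0$, $y(j)=\infty$ and
$y(x)=-A/B$, so that $(\tau_c\circ f)/\tau$ tends to $y^A(1-y)^C$. If $A>0$,
then $|ds_i/dy|\sim|\tau|^{1/A}$ at $i$. If $A<0$, then on the neck of this
branch $\tau_c\circ f$ is equivalent both to $\tau y^A$ and to $s_*^{-A}$.
So on the Belyi function of the branch, $\tau^{1/A}y$ tends to the
coordinate which vanishes at $i$ and is equivalent to $1/s_*$ at $*$, up to
a root of unity. This gives $|ds_i/dy|\sim e^{\ell_{i*}}|\tau|^{1/A}$. The
same holds for $j$ in the coordinate $1/y$, with the same $|\tau|$. Agreeing
that $\ell_{i*}=0$ if $A>0$ and $\ell_{j*}=0$ if $B>0$, we obtain
$$|g_1|\sim e^{\ell_{i*}}\,|A/B|\,|\tau|^{1/A},\qquad
  |g_2|\sim e^{\ell_{j*}}\,|B/A|\,|\tau|^{1/B}.$$

The first relation in (\ref{reciprocity}) now reads
$\sum_c\oint u_c\xi^X_c\,d\xi^Y_c=0$. By (\ref{isotropy}),
$$\sum_c\oint(u_c\xi^X_c-\xi^{UX}_c)\,d\xi^Y_c=0\qquad\text{for all }Y.$$
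The series in parentheses have no positive part, so this shows that they
have no negative part either. In the second relation,
$$o_1l_2-o_2l_1=\frac{\ell_{j*}}A-\frac{\ell_{i*}}B
 -\Big(\frac1A+\frac1B\Big)\log\Big|\frac AB\Big| .$$
The first term sums to
$\sum_{c,a}a\,(u_c\xi^X_c)_a\,S(\partial/\partial p_{c,a},Y)=S(UX,Y)$, and
in the same way the second sums to $-S(X,UY)$. Since $A+B=-C$, the third
sums to
$$\sum_c\sum_{A+B+C=0}(\log|A|-\log|B|)\,(\xi^X_c)_A\,(\xi^Y_c)_B\,C\,(u_c)_C,$$
which is the opposite of the right hand side in the statement.
\end{proof}

Let $\Pi$ be the locus where $p_{1,a}=p_{\infty,a}=\delta_{a1}$ for all $a$.
Only the identity map has nonzero weight on $\Pi$, so $G=0$ and
$u_0=q/z+\sum p_{0,a}z^a$ there.

\begin{lemma}\label{flows}\leavevmode
\begin{enumerate}
\item The moments $m_n=\oint u_c^n\,dz/z$ do not depend on $c$. For
 $c\in\{1,\infty\}$ and $n\ge1$, the span of the fields $U^r(E_0-E_c)$,
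 $r\ge 0$, contains a field $V_{c,n}$ whose series $\xi$ are, up to
 constants, $u_c^n$ in color $c$, $-u_0^n$ in color $0$, and $0$ in the
 third color.
\item Let $\Xi\in R$ be annihilated by all $V_{c,n}$. If $q^m$ divides
 $\Xi|_\Pi$, then $q^m$ divides $\Xi$.
\item There is a unique series $\tu=q/z+\sum_{a\ge1}\tilde p_az^a$ over $R$
 with moments $m_n$. Moreover $\tilde p_1$ is invertible.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $m_1=0$, and $V_{c,1}=E_0-E_c$ works by (\ref{euler}). Given
$V_{c,n}$, relation (\ref{isotropy}) for $X=V_{c,n}$ and $Y=E_0$ shows that
$u_c$ and $u_0$ have the same moment $m_{n+1}$. By Proposition \ref{weil} we
can continue with $V_{c,n+1}=UV_{c,n}+m_nV_{c,1}$.

(2) It is enough to treat the lowest coefficient $\Xi_0$ of $\Xi$ in $q$,
and to show that $\Xi_0|_\Pi=0$ forces $\Xi_0=0$. Modulo $q$ we have
$u_c^n=p_{c,1}^nz^n+\cdots$. So the equations $V_{c,n}\Xi=0$ form a
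triangular system, which expresses each $\partial\Xi_0/\partial p_{c,a}$
with $c\ne0$ as a combination of the $\partial\Xi_0/\partial p_{0,b}$. If
$\Xi_0$ vanishes to order $r\ge1$ along $\Pi$, so do all these derivatives,
and then $\Xi_0$ vanishes to order $r+1$. Hence $\Xi_0=0$.

(3) Put $r_a=q^a\tilde p_a$. The moment of order $a+1$ of $\tu$ is
$(a+1)r_a$ plus a polynomial in $r_1,\dots,r_{a-1}$. This defines $r_a$ as a
polynomial in the $m_n$. The $V_{c,n}$ annihilate the moments, as one sees
in the third color, and $r_a|_\Pi=q^ap_{0,a}$. So $q^a$ divides $r_a$ by
(2). Finally $\tilde p_1=m_2/2q$ is congruent to
$p_{0,1}p_{1,1}p_{\infty,1}$ modulo $q$.
\end{proof}

The $r_a$ play the role of the free cumulants of a Young diagram \cite{Bi}.
Define $\teta$ and $\txi^X$ from $\tu$ as we did from $u_c$. The series
$\txi^X$ has only positive powers of $z$. Among such series it is
characterized by the triangular system
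\begin{equation}\label{transfer}
\oint\tu^n\,d\txi^X=\frac{Xm_{n+1}}{n+1}=\oint u_0^n\,d\xi^X_0,
\qquad n\ge1 .
\end{equation}
Since $\oint u^nd(u\xi)=\frac n{n+1}\oint u^{n+1}d\xi$ for any $u$ and
$\xi$, we deduce that
\begin{equation}\label{tilde}
\txi^{UX}=\tu\,\txi^X+\text{const},\qquad \txi^{E_c}=\teta+\tu .
\end{equation}

\subsection{Solution of the reciprocity equation}

Let $u$ be one of $u_0,u_1,u_\infty,\tu$, and let $\eta$ be the
corresponding primitive of $u\,dz/z$. In double integrals the indices 1 and
2 denote evaluation at $z$ and at $w$, and
$\nabla\varphi=\varphi(z)-\varphi(w)$. The series $\nabla u/(z-w)$ is
invertible in $\B$, because modulo $q$ it is a power series with invertible
constant term. So $\nabla\varphi/\nabla u$ and $d\varphi/du$ lie in $\B$ for
all $\varphi(z)\in\B$.

\begin{defi}
With the kernel $H=\sum_{N\ne0}\frac{\log|N|}N\,(z/w)^N$, we set
$$T_u(\varphi,\psi)=\oint\!\!\oint H\,\frac{\nabla\varphi}{\nabla u}\,
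 du_1\,d\psi_2,$$
$$K_u(\varphi,\psi)=T_u(\varphi,\psi)+T_u(\psi,\varphi),\qquad
\kappa(u)=T_u(\eta,\eta).$$
\end{defi}

Modulo each power of $q$ only finitely many $N$ contribute. The kernel $H$
changes sign when $z$ and $w$ are exchanged, and $\oint_wH\,d\psi_2=L\psi$.
The form $K_u$ does not see constants.

\begin{lemma}\label{K}
We have
\begin{enumerate}
\item $K_u(u\varphi,\psi)-K_u(\varphi,u\psi)
 =\oint(\varphi\,L\psi-\psi\,L\varphi)\,du$;
\item $K_u(u,\psi)=\oint L\psi\,du$;
\item $K_u(\eta,\xi)=X\kappa(u)+\oint L\eta\,d\xi$, where $\xi=X\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Expanding, we get
$$T_u(u\varphi,\psi)-T_u(\varphi,u\psi)=\oint\varphi\,L\psi\,du
 -\oint\!\!\oint H\,\frac{\nabla\varphi}{\nabla u}\,\psi_2\,du_1du_2 .$$
As $H$ is antisymmetric, $\psi_2$ can be replaced by $-\frac12\nabla\psi$.
The last term is thus symmetric in $\varphi$ and $\psi$. It disappears when
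we subtract the same identity with $\varphi$ and $\psi$ exchanged.

(2) We have $T_u(u,\psi)=\oint L\psi\,du$, and $T_u(\psi,u)=0$ by
antisymmetry.

(3) Put $v=d\xi/du$. A Lie derivative has zero integral, so under the
integral sign we may replace $X$ by
$\delta=X-v_1z\partial_z-v_2w\partial_w$. We have
$$\delta u=0,\qquad\delta\eta=\xi-uv,\qquad\delta(d\eta)=-u\,dv,\qquad
(\delta H)\,d\eta_2=u_2\,\nabla v\;d_wH .$$
After an integration by parts in $w$,
\begin{align*}
X\kappa(u)&=\oint\!\!\oint H\,du_1\Big[
 -d_w\Big(\frac{u_2\nabla v\,\nabla\eta}{\nabla u}\Big)
 +\frac{\nabla(\xi-uv)}{\nabla u}\,d\eta_2
 -\frac{u_2\nabla\eta}{\nabla u}\,dv_2\Big]\\
&=\oint\!\!\oint H\,du_1\Big[
 \Big(\frac{\nabla\xi}{\nabla u}-v_1\Big)d\eta_2
 -\frac{u_1\nabla v\,\nabla\eta}{(\nabla u)^2}\,du_2\Big].
\end{align*}
The first term in the last bracket gives
$T_u(\xi,\eta)-\oint L\eta\,d\xi$. In the second, antisymmetry allows us to
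replace $u_1$ by $\frac12\nabla u$, and then $-\frac12\nabla v$ by $v_2$. It
gives $T_u(\eta,\xi)$.
\end{proof}

\begin{thm}\label{formula}
For all vector fields $X$ and $Y$,
$$S(X,Y)=\sum_cK_{u_c}(\xi^X_c,\xi^Y_c)-K_{\tu}(\txi^X,\txi^Y),
\qquad G=\sum_c\kappa(u_c)-\kappa(\tu).$$
\end{thm}
\begin{proof}
Let $Z(X,Y)$ and $\Xi$ be the differences between the two sides of these
formulas. The series $\tu$ and $\teta$ have a simple pole, $\txi^X$ has only
positive powers, and $L$ kills $z^{\pm1}$. So for $\tu$ the single integrals
of Lemma \ref{K} vanish when $\varphi,\psi,\xi$ are of the form $\txi^X$.
Comparing Lemma \ref{K} with Proposition \ref{weil} and (\ref{SE}), and
using (\ref{euler}) and (\ref{tilde}), we obtain
$$Z(UX,Y)=Z(X,UY),\qquad Z(E_c,X)=X\Xi .$$
Thus $E_0-E_c$ lies in the kernel of the symmetric form $Z$, and this kernel
is stable under $U$. It contains all $V_{c,n}$, so
$V_{c,n}\Xi=Z(E_0,V_{c,n})=0$.

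On $\Pi$ we have $G=0$ and $u_0=\tu$, while $u_1$ and $u_\infty$ are of the
form $z+O(1/z)$. For such a series, $\nabla\eta/\nabla u$ has no positive
power of $z$ or $w$. Only $N=\pm1$ can then contribute to $\kappa(u)$, so
$\kappa(u)=0$. Hence $\Xi|_\Pi=0$, and $\Xi=0$ by Lemma \ref{flows}.

The kernel of $Z$ now contains all $U^{n-1}E_c$. Suppose that
$Z(\cdot,Y)\ne0$ for some $Y$, and consider the lowest coefficient in $q$ of
this linear form. It involves only finitely many $X_{c,a}$, since modulo a
power of $q$ all exponents in our series are bounded below. Let $n$ be the
largest $a$ that occurs. Modulo $q$, the series $\xi_{c'}$ of $U^{n-1}E_c$
is $(1-\delta_{cc'})\,p_{c',1}^nz^n+O(z^{n+1})$. The matrix
$(1-\delta_{cc'})$ is invertible, so none of the $X_{c',n}$ occurs, a
contradiction.
\end{proof}

\section{Random triangulations}

\subsection{Uniform weights}

From now on, after all derivatives are taken, we set every $p_{c,a}$ equal
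to 1. The three series $u_c$ become one series
$$u=\frac z{1-z}+W,\qquad W=\sum_{a\ge1}W_az^{-a}.$$
Let $\xi$ be a primitive of $(q\partial_qu)\,dz/z$. Since
$\Lambda_cF=q\partial_qF$, we have
$\xi^{\Lambda_c}_{c'}=\xi+\delta_{cc'}u$ up to a constant. By
(\ref{transfer}), $\txi=\txi^{\Lambda_c}$ does not depend on $c$. For
$c\ne c'$, Theorem \ref{formula} becomes
\begin{equation}\label{uniform}
\begin{aligned}
S(\Lambda_c,\Lambda_{c'})&=3K_u(\xi,\xi)+2K_u(u,\xi)-K_{\tu}(\txi,\txi),\\
G&=\tfrac32K_u(\eta,\eta)-\tfrac12K_{\tu}(\teta,\teta).
\end{aligned}
\end{equation}
We call $\tilde z$ the variable of $\tu$. We introduce a small parameter
$h$ by
$$q=\alpha(1-2\alpha),\qquad \alpha=h^2,\qquad
\varkappa=\frac h{1-2\alpha},\qquad \eps=1-4\alpha=\sqrt{1-8q}.$$

\begin{lemma}\label{curve}
Near the circle $|\zeta|=2$, the series $u(z)$ and $\tu(\tilde z)$ are
parametrized by
$$u=\tu=\varkappa\Big(\zeta+3h+\frac1\zeta\Big),\qquad
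z=\frac{h(\zeta+h)^2}{\zeta(1+h\zeta)},\qquad
\tilde z=\frac{z}{(1+u)^2}=\frac{q\,\zeta}{\varkappa(1+h\zeta)^3}.$$
Up to constants, $\xi=-\varkappa/\zeta$ and $\txi=\varkappa\zeta$. Moreover
$q\partial_qF=\frac14-\eps^2/(1+\eps)^2$.
\end{lemma}
\begin{proof}
The series $W_a$ counts rooted bipartite planar maps with root face of
degree $2a$, by edges. Deleting the root edge as in \cite{Tu} gives, with
$W_0=1$,
$$W_a=q\sum_{i+j=a-1}W_iW_j+q\sum_{j\ge a}W_j .$$
These equations determine the $W_a$. They say that
$(1+W)^2+\frac{zW}{1-z}-\frac{zW}q$ has only positive powers of $z$.

Now define $W=u-z/(1-z)$ by the formulas of the statement. The function $z$
is injective on $\{|\zeta|\ge2\}\cup\{\infty\}$. There $W$ has no pole, and
it vanishes at the pole $\zeta=-1/h$ of $z$. So $W$ is a series in $1/z$
without constant term, with $W_a=O(h^a)$. Substitution gives
$$(1+W)^2+\frac{zW}{1-z}-\frac{zW}q
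=\frac{\alpha(1-3\alpha)}{(1-2\alpha)^2}\cdot\frac z{1-z}.$$
This proves the parametrization of $u$. Letting $z\to1$ we also get
$q\partial_qF=W(1)=\alpha(1-3\alpha)/(1-2\alpha)^2$, which is the announced
value.

At $\zeta=0$ we have $u=q/\tilde z+O(\tilde z)$. Since $z/\tilde z$ is a
function of $u$, the moments of $u$ in $z$ and in $\tilde z$ agree. This
identifies $\tu$. Next, $d\xi$ equals
$$\frac{q}{\partial_hq}\left(\partial_hu\;\partial_\zeta\log z
 -\partial_\zeta u\;\partial_h\log z\right)d\zeta
 =\frac{\varkappa\,d\zeta}{\zeta^2}.$$
Finally $\varkappa\zeta=\xi+u+\text{const}$ has only positive powers of
$\tilde z$ and satisfies (\ref{transfer}).
\end{proof}

For small $h$ our expansions converge on $|\zeta|=|\omega|=2$, where
$\nabla u/\nabla z$ and $\nabla u/\nabla\tilde z$ are close to
$1-1/(\zeta\omega)$. So $\oint$ becomes a contour integral divided by
$2\pi i$. Grouping $N$ with $-N$, we get
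\begin{equation}\label{contour}
K_u(\varphi,\psi)=\sum_{N\ge2}\frac{\log N}N
 \oint\!\!\oint\Big(\frac{z(\zeta)}{z(\omega)}\Big)^N\Omega,
\end{equation}
where
$$\Omega=\frac{\nabla\varphi\,(du_1d\psi_2-d\psi_1du_2)
 +\nabla\psi\,(du_1d\varphi_2-d\varphi_1du_2)}{\nabla u}.$$
The same holds for $K_{\tu}$ with $\tilde z$ in place of $z$. The
denominator of $\Omega$ creates a pole along $\zeta\omega=1$ only.

The series $\alpha(q)$ has nonnegative coefficients. On the disk
$|q|\le\frac18$ we have $|\alpha|\le\frac14$, with equality only at
$q=\frac18$. We call a series in $q$ \emph{regular} if it is a holomorphic
function of $\alpha$ on a neighborhood of the image of this disk.

\begin{lemma}\label{regular}
The series $K_u(\varphi,\psi)$ is regular for
$\varphi,\psi\in\{u,\xi,\eta\}$. If $\chi$ has polynomial growth, then
$\sum\chi(a)W_a$ and $\sum\chi(a)\,q\partial_qW_a$ are regular.
\end{lemma}
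\begin{proof}
Use the variables $y=y(\zeta)=\frac{\zeta+h}{h(1+h\zeta)}$ and
$y'=y(1/\omega)$. Then
$$z(\zeta)=\frac{\alpha(1-\alpha)y^2}{y-1},\qquad
z(\omega)=\frac{1-\alpha}{y'(1-\alpha y')},$$
$$1+u(\zeta)=\frac{(1-\alpha)^2y}{(1-2\alpha)(y-1)(1-\alpha y)},$$
and $u(\omega)$ is the same function of $y'$. So $\nabla u$ vanishes only
when $y=y'$ or $\alpha yy'=1$. The forms $du$, $d\xi$, $d\eta$ are rational
in $\alpha$ and in $y$ or $y'$, with poles among $0,1,1/\alpha,\infty$, and
they have no period around $[0,1]$.

For small $h$ the two contours are close to $|y|=2/|h|$ and
$|y'|=1/(2|h|)$. Shrink the second to a thin loop around $[0,1]$, and then
the first to $|y|=2$. No pole is crossed. The new contours do not depend on
$\alpha$, and on them the integrand is holomorphic for $|\alpha|\le\frac14$.

Let $|q|\le\frac18$. Then
$|\alpha(1-\alpha)|=\frac12|\alpha+q|\le\frac3{16}$, so
$|z(\zeta)|\le\frac34$ on $|y|=2$. For $y'\in[0,1]$ we have
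$$|y'(1-\alpha y')|\le y'|1-\alpha|+(1-y')|\alpha|\le|1-\alpha|,$$
so $|z(\omega)|\ge\frac9{10}$ if the loop is thin enough. Hence
(\ref{contour}) converges geometrically on a neighborhood of the set of
these $\alpha$. The last assertion follows in the same way from
$W_a=\oint z^a\,d\eta$ and $q\partial_qW_a=\oint z^a\,d\xi$, taken on
$|y|=2$.
\end{proof}

All logarithms will come from $K_{\tu}$. Put
$[\varphi](\zeta)=\varphi(\zeta)-\varphi(1/\zeta)$, and write
$$\Theta(\zeta)=\frac{\tilde z(\zeta)}{\tilde z(1/\zeta)}
=\zeta^2\Big(\frac{1+h/\zeta}{1+h\zeta}\Big)^3,\qquad
\Theta(e^{i\theta})=e^{i\rho(\theta)},$$
where $\rho(0)=0$ and $\rho(\pi)=2\pi$. Recall Kummer's Fourier series
\cite{Ku}: for $0<y<1$,
$$\frac1\pi\sum_{N\ge2}\frac{\log N}N\sin2\pi Ny
=\frac12\log\frac{\Gamma(y)}{\Gamma(1-y)}
+\Big(y-\frac12\Big)(\gamma_E+\log2\pi),$$
where $\gamma_E$ is Euler's constant. We denote this function by $g(y)$.

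\begin{lemma}\label{singular}
For $\varphi,\psi\in\{\txi,\teta\}$ we have
\begin{equation}\label{kummer}
K_{\tu}(\varphi,\psi)=\int_0^\pi g\Big(\frac{\rho(\theta)}{2\pi}\Big)\,
dJ(\theta),\qquad J(\theta)=\big([\varphi][\psi]\big)(e^{i\theta}).
\end{equation}
This function is holomorphic for $|\alpha|<\frac14$. Near $\eps=0$ it has
the form $P(\eps)+Q(\eps)\log\eps$, with $P,Q$ holomorphic and $Q(0)=0$.
Moreover
$$Q=-18\,\eps+O(\eps^2)\ \text{ for }(\txi,\txi),\qquad
Q=-\tfrac{288}{25}\,\eps^5+O(\eps^6)\ \text{ for }(\teta,\teta).$$
\end{lemma}
\begin{proof}
The functions $\txi$ and $\teta$ are meromorphic on $|\zeta|<1/|h|$, with
at most a simple pole at $0$ and no other pole. Shrink the $\zeta$-contour
in (\ref{contour}). There is no residue at $0$, because $\Omega$ has at most
a double pole there and $N\ge2$. The residue at $\zeta=1/\omega$ is
$-\Theta(\omega)^{-N}d([\varphi][\psi])(\omega)$. We move $\omega$ to the
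unit circle. As $J$ is even and $\rho$ is odd, the double integral equals
$\frac1\pi\int_0^\pi\sin N\rho\;dJ$. For small real $h$ we can sum over $N$,
since Kummer's series converges in $L^2$. This gives (\ref{kummer}).

We have
$$\rho'(\theta)=2-\frac{3he^{i\theta}}{1+he^{i\theta}}
 -\frac{3he^{-i\theta}}{1+he^{-i\theta}} .$$
Its real part is positive for complex $|h|<\frac12$. So
$0<\operatorname{Re}\rho<2\pi$ on $(0,\pi)$, and (\ref{kummer}) is
holomorphic in $h$ on this disk. It is even in $h$, being a series in $q$.

For $h=\frac12$, the derivative $\rho'$ is positive on $(0,\pi]$. So for a
small fixed $\theta_0$, the integral over $[\theta_0,\pi]$ is holomorphic
near $\eps=0$. Near $\theta=\eps=0$ we have $\varkappa=1+O(\eps)$ and
$$\rho=\big(\tfrac23\eps+O(\eps^2)\big)\theta
 +\big(\tfrac2{27}+O(\eps)\big)\theta^3+O(\theta^5).$$
By Weierstrass preparation, $\rho=\theta(\theta^2+b)\,e(\theta^2,\eps)$,
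where $b=9\eps+O(\eps^2)$ and $e(0,0)=\frac2{27}$. The function
$g(y)+\frac12\log y$ is holomorphic at $0$. Write $J=j(\theta^2)$, so that
$j(0)=0$. Up to functions holomorphic in $\eps$, the integral
(\ref{kummer}) is then
$$-\frac12\int_0^{\theta_0^2}\log(t+b)\;d\big(j(t)-j(-b)\big).$$
An integration by parts reduces it further to $-\frac12j(-b)\log b$. Thus
$Q=-\frac12J(\theta_*)$, where $\theta_*^2=-b$, and in particular $Q(0)=0$.

We have $[\txi]=2i\varkappa\sin\theta$, so
$[\txi]^2=4b+O(\eps^2)=36\eps+O(\eps^2)$ at $\theta_*$. Next,
$d[\teta]=iu\,d\rho$, and $\rho$ vanishes at $0$ and at $\theta_*$. Since
$du=-2\varkappa\sin\theta\,d\theta$, the value of $[\teta]$ at $\theta_*$ is
$$-i\int_0^{\theta_*}\rho\,du\sim
\frac{4i}{27}\int_0^{\theta_*}\theta^2(\theta^2+b)\,d\theta
=\frac{8i}{405}\,b\,\theta_*^3 .$$
Its square is equivalent to $(\frac8{405})^2b^5$, hence to
$\frac{576}{25}\eps^5$.
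\end{proof}

\begin{exa}
The formulas can be tested by hand. Put
$$M(f)=\sum_{i\in I_0,\,j\in I_\infty}a_ia_j\ell_{ij}+d(D_0+D_\infty).$$
The added term cancels $2K_u(u,\xi)$ in (\ref{uniform}). Computing
$K_u(\xi,\xi)$ by a residue at $\omega=\infty$, we find
\begin{align*}
\sum_f\wt(f)M(f)&=2\varkappa^2\sum_{N\ge2}\frac{\log N}N\oint
\left((\zeta^{-2}-\zeta^2)\Theta^N-3\zeta^{-2}z^N\right)\frac{d\zeta}\zeta\\
&=12\log2\;q^2+72\log3\;q^3+(812\log2+54\log3)\,q^4+\cdots
\end{align*}
The coefficient of $q^4$ agrees with the following list of all Belyi
functions of degree 4, grouped by permutations of the colors.
$$\begin{array}{c|c|c}
f&\sum1/|\Aut f|&M(f)\\\hline
\text{polynomials}&39/4&64\log2\\
(z^2+1)^2/4z^2&1/4&48\log2\\
z^3(2-z)/(2z-1)&1&32\log2+18\log3\\
z^3(z+8)/(64z-64)&3&48\log2+12\log3
\end{array}$$
\end{exa}

\subsection{The exponents}

Choose a Belyi function $f$ of degree $d$ with probability proportional to
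$1/|\Aut f|$. This is the law of a uniform rooted Eulerian triangulation of
the sphere with $2d$ faces. Then choose independently one vertex of each
color, the vertex $i$ with probability $a_i/d$, and uniformize so that the
vertex of color $c$ is the point $c$. Let $r=1/|s_i'(0)|$ be the conformal
radius of the cell of the vertex $i$ placed at the origin.

\begin{thm}\label{main}
There are constants $C_1,C_2,C_3$ such that, as $d\to\infty$,
\begin{align*}
\EE\Big[\log\frac{\det'\Delta}{\Area}\Big]
 &=C_1d-\frac35\log d+C_2+O(d^{-1/2}),\\
\EE[\log r]&=-\frac32\log d+C_3+O(d^{-1/2}).
\end{align*}
\end{thm}
\begin{proof}
By Lemmas \ref{regular} and \ref{singular}, the series (\ref{uniform})
extend holomorphically to a disk of radius greater than $\frac18$, slit
along $[\frac18,\infty)$. Near $\eps=0$,
\begin{align*}
S(\Lambda_c,\Lambda_{c'})&=P_1(\eps)+\big(18\eps+O(\eps^2)\big)\log\eps,\\
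G&=P_2(\eps)+\big(\tfrac{144}{25}\eps^5+O(\eps^6)\big)\log\eps,
\end{align*}
where $P_1$, $P_2$ and the factors of $\log\eps$ are holomorphic.

We claim that $P_2$ has no linear term. Indeed $q\partial_qG=\Lambda_0G$. By
(\ref{SE}), this differs from $S(E_0,\Lambda_0)$ by sums of the two kinds
considered in Lemma \ref{regular}. By Theorem \ref{formula},
$S(E_0,\Lambda_0)$ is regular up to the term $-K_{\tu}(\teta,\txi)$. So
$q\partial_qG$ stays bounded as $\eps\to0^+$, whereas $q\partial_q\eps$ does
not.

We now apply singularity analysis \cite[Theorems VI.1--VI.3]{FS}. For odd
$m$, the coefficient $[q^d]\eps^m$ is $8^dd^{-1-m/2}$ times an asymptotic
series in $1/d$ with nonzero constant term, and
$$[q^d]\,\eps^m\log\eps=\Big(-\tfrac12\log d+\text{const}
 +O\big(\tfrac{\log d}d\big)\Big)[q^d]\,\eps^m .$$
For even $m$, the power $\eps^m$ is a polynomial in $q$, and
$[q^d]\,\eps^m\log\eps=O(8^dd^{-1-m/2})$. By Lemma \ref{curve}, the lowest
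odd terms of $F$ and of $(q\partial_q)^2F$ are $-\frac45\eps^5$ and
$-3\eps$.

The mean length between any two of the three chosen vertices is therefore
$$\frac{[q^d]\,S(\Lambda_c,\Lambda_{c'})}{[q^d]\,(q\partial_q)^2F}
=3\log d+\text{const}+O(d^{-1/2}),$$
and (\ref{radius}) gives the second formula. In the same way,
$$\EE[k(f)]=\frac{[q^d]\,G}{[q^d]\,F}
=\text{const}\cdot d+\frac{18}5\log d+\text{const}+O(d^{-1/2}).$$
Finally, the generating series of $\sum_j\chi(a_j)$ is
$3\sum\chi(a)W_a/a$. By Lemma \ref{regular} it is regular and has no term
linear in $\eps$. So the mean of this sum is
$\text{const}\cdot d+\text{const}+O(1/d)$, and Proposition \ref{det} gives
the first formula.
\end{proof}

It remains to compare these numbers with the predictions. According to
\cite{KPZ,Da,DK}, for $\mathbf c<1$ one should have
$$Z_d(\mathbf c)=\sum_{\deg f=d}\frac1{|\Aut f|}
\Big(\frac{\det'\Delta}{\Area}\Big)^{-\mathbf c/2}
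\sim C(\mathbf c)\,e^{\mu(\mathbf c)d}\,d^{\gamma_s(\mathbf c)-3},$$
where
$$\gamma_s(\mathbf c)
=\frac{\mathbf c-1-\sqrt{(1-\mathbf c)(25-\mathbf c)}}{12}
=-\frac12+\frac3{10}\,\mathbf c+O(\mathbf c^2).$$
The value $-\frac12$ is the classical exponent of planar maps. By Theorem
\ref{main}, the coefficient of $\log d$ in
$\partial_{\mathbf c}\log Z_d(0)$ is indeed $\frac3{10}$. As for the cells,
the Liouville measure of pure gravity has parameter $\gamma^2=\frac83$ and
dimension $2-\gamma^2/2=\frac23$ (see \cite{RV}). A ball of mass $1/d$ around
a typical point thus has radius $d^{-3/2+o(1)}$, in agreement with the
second formula.

Weil reciprocity is linear in the logarithms, and gives access to means
only. We do not prove concentration around these means, nor the prediction
for $Z_d(\mathbf c)$ at any $\mathbf c\ne0$. Theorem \ref{formula} holds for
arbitrary weights, but we have carried out the asymptotic analysis for
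uniform weights only.

\end{document}
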